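\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\title{Blocking and counting trajectories\\ in polyhedral billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\maketitle

\begin{abstract}
\noindent Two points of a billiard table are finitely blocked when some
finite set of other points intercepts all the trajectories between them.
We prove that, in any dimension, all pairs of points of a polyhedron are
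finitely blocked if and only if the reflections in its faces generate a
discrete group. In dimensions two and three we also count the
trajectories: for every table and almost every pair of points, the number
of those of length at most $T$ is asymptotic to the volume of the ball of
radius $T$ divided by the volume of the table. No assumption is made on
the angles.
\end{abstract}

\section{Introduction}

By a polyhedron we mean a finite union $\P\subset\R^d$ of
$d$-dimensional simplices, $d\ge2$, whose interior is connected. Billiard
trajectories reflect in the faces and stop at the edges. A pair $(x,y)$ is
\emph{finitely blocked} if a finite subset of $\P\setminus\{x,y\}$ meets
all the trajectories from $x$ to $y$. When this holds for all pairs, $\P$
has the \emph{finite blocking property}.

Monteil \cite{M1} found rational polygons without this property,
contradicting \cite{HS}. After work of Monteil \cite{M2} and Gutkin
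\cite{G} on Veech surfaces, Leli\`evre, Monteil and Weiss \cite{LMW} proved
that it characterizes torus covers among translation surfaces. Apisa and
Wright \cite{AW} then described the finitely blocked pairs of rational
polygons. These two papers rest on the description of
$GL_2(\R)$-orbit closures \cite{EMM}, which is not available in dimension
$d\ge3$, even for rational polyhedra. Our first goal is a classification
in all dimensions. Let $\Gamma$ be the group generated by the reflections
in the hyperplanes of the faces of $\P$.

\begin{thm}\label{block}
Let $\P\subset\R^d$ be a polyhedron. If $\Gamma$ is discrete, $\P$ has the
finite blocking property. Otherwise, the finitely blocked pairs form a
meagre subset of $\P\times\P$.
\end{thm}

Our second goal is to find how many trajectories there are to block. Let
$N(x,y,T)$ be the number of trajectories from $x$ to $y$ of length at most
$T$, and let $B_T\subset\R^d$ be the ball of radius $T$.

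\begin{thm}\label{count}
Let $\P$ be any polygon in $\R^2$ or any polyhedron in $\R^3$. For almost
every $(x,y)\in\P\times\P$, as $T\to\infty$,
$$N(x,y,T)=\frac{\vol B_T}{\vol\P}\Big(1+O_{x,y}\big((\log T)^{-1/7}\big)\Big).$$
\end{thm}

For rational polygons, counting functions of this kind have quadratic
upper bounds \cite{Ma}. Exact asymptotics are known for Veech surfaces and
their branched covers \cite{V,EMW} and for almost every translation surface
\cite{EM}. For an arbitrary translation surface, the results of \cite{EMM}
require an extra average in $\log T$. For an arbitrary polygon, averaging
over the points gives almost everywhere an upper bound $T^{2+\varepsilon}$
(see \cite{GR} for this method). To our knowledge, Theorem~\ref{count} is
new even for general rational polygons. In dimension three, its main term
is the usual formula of room acoustics for the number of echoes, which is
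derived there for rectangular rooms \cite{K}.

Both theorems come from Proposition~\ref{main}. We stretch the flat metric
in one direction and differentiate a resolvent twice. The computation is
modelled on Forni's variational formulas along Teichm\"uller discs
\cite{F}, and takes place in a horizontal Sobolev space as in Forni and
Moll \cite{FM}. The closest earlier work on irrational tables is the proof
of ergodicity for irrational triangles \cite{O}, which also uses segments
of length $T$ with clearance of order $1/T$.

\section{The unfolding}\label{setup}

Let $\Sigma$ be the set of points near which $\P$ is neither the whole
space nor a half-space. It lies in the $(d-2)$-skeleton of a triangulation
of $\P$. A trajectory from $x$ to $y$ unfolds to a segment $[x,gy]$ with
$g\in\Gamma$.

Let $\Gamma'$ be a quotient of $\Gamma$ through which the determinant
factors. In $(\P\setminus\Sigma)\times\Gamma'$, identify $(x,g)$ with
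$(x,gr)$ when $x$ lies on a face whose reflection is $r$. We get a
connected flat manifold, whose geodesics project to billiard trajectories.
For $\Gamma'=\{\pm1\}$ it is the \emph{double} of $\P$. In this section
and the next, $M$ is such a manifold with $\Gamma'$ finite. Constants
implied by $\lesssim$ depend only on $M$ and on a bump function fixed
below.

Let $\F$ be the bundle of orthonormal frames of $M$. We give $M$ and $\F$
their natural probability measures, denoted by $|\cdot|$. Parallel motion
of a frame along its $j$-th vector defines a vector field $\partial_j$ on
$\F$. These fields commute and preserve the measure. The flow
$\varphi_\tau$ of $\partial_1$ is the geodesic flow.

We allow functions on $M$ and $\F$ to take values in a flat Hermitian line
bundle over $M$, and compare their values along geodesics by parallel
transport. We write $\ip{\cdot}{\cdot}$ for the real part of the $L^2$
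product. Let $H$ be the completion of $C_c^\infty(\F)$ for the norm
$(\|u\|^2+\sum\|\partial_ju\|^2)^{1/2}$. Integration by parts gives
\begin{equation}\label{comm}
\ip{\partial_iu}{\partial_j\psi}=\ip{\partial_ju}{\partial_i\psi}
\qquad(u,\psi\in H).
\end{equation}

For $t\ge0$, set
$$Z_1=e^t\partial_1,\qquad Z_i=e^{-t}\partial_i\quad(i\ge2).$$
For $\xi\in\R^d$, let $\omega\mapsto\omega+\xi$ be the time-one map of
$\sum\xi_jZ_j$. It is injective and preserves the measure where it is
defined. For $0<\eta\le1$, let $G=G(t,\eta)$ be the open set of frames
$\omega$ such that $\omega+\xi$ is defined for all $\xi$ in the box
$\Omega=[-2,2]\times[-\eta,\eta]^{d-1}$.

\begin{lem}\label{bad}
$|\F\setminus G(t,\eta)|\lesssim\eta$.
\end{lem}

\begin{proof}
The Euclidean distance to $\Sigma$ lifts to a $1$-Lipschitz function
$\delta$ on $M$. The sets $\{\delta\ge r\}$ are compact and
$|\{\delta\le r\}|\lesssim r^2$. Take $r=d\eta e^{-t}$. If the geodesic of
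$\omega$ stays in $\{\delta>r\}$ for $|\tau|\le2e^t$, the tube of radius
$r$ around it is an immersed convex Euclidean cylinder, so $\omega\in G$.
Otherwise the geodesic is in $\{\delta\le2r\}$ at one of the $O(e^t/r)$
times of $r\Z\cap[-2e^t,2e^t]$. This happens with probability
$O(e^tr)=O(\eta)$.
\end{proof}

In particular, almost every geodesic is defined for all time. For a smooth
function $k$ supported in $\Omega$, define
$$S_kf(\omega)=\int k(\xi)f(\omega+\xi)\,d\xi\quad(\omega\in G),
\qquad S_kf=0\ \text{ outside }G.$$
Then $\|S_kf\|\le\|k\|_{L^1}\|f\|$. By flatness, the derivative of
$\omega+\xi$ in $\xi_j$ is $Z_j$. Writing $k_j=\partial k/\partial\xi_j$,
we get
\begin{equation}\label{parts}
S_kZ_j\psi=-S_{k_j}\psi\quad(\psi\in H),\qquad
Z_jS_k^*f=S_{k_j}^*f\quad(f\in C_c^\infty(G)),
\end{equation}
and in the second formula $S_k^*f\in C_c^\infty(\F)$.

Fix an even smooth probability density $\varrho$ supported in $(-1,1)$, and
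put $\varrho_\eta(r)=\eta^{-1}\varrho(r/\eta)$. We will use
$$k^\eta(\xi)=\varrho(\xi_1)\prod_{i\ge2}\varrho_\eta(\xi_i),\qquad
\A_tf=\int\varrho(r)\,f\circ\varphi_{re^t}\,dr.$$
On $G$, the averages $S_{k^\eta}f$ and $\A_tf$ differ only by transverse
displacements of length $O(e^{-t})$.

\section{The main estimate}

For $h\in L^2(M)$, seen also as a function on $\F$, let
$$\|h\|_*=\sup\{\ip h\psi:\psi\in C_c^\infty(M),\ \|\nabla\psi\|\le1\}.$$

\begin{prop}\label{main}
Let $k$ be a smooth probability density supported in $\Omega$. For
$t\ge1$, $n\ge1$ and $0<s\le1$,
\begin{align}
\|S_kh\|&\lesssim\|k\|_{W^{1,1}}\|h\|_*,\label{est1}\\
\frac1n\int_n^{2n}\|S_kh\|^2\,dt&\lesssim
\Big(s+\frac{\|k\|_{W^{2,1}}^2}{sn}\Big)\|h\|_*^2.\label{est2}
\end{align}
\end{prop}

\begin{proof}
For a symmetric matrix $p$, let
$\E_p(u,\psi)=\sum p_{ij}\ip{\partial_iu}{\partial_j\psi}$. When $p$ is
positive definite, let $u\in H$ be the solution of
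\begin{equation}\label{weak}
\E_p(u,\psi)+s\ip u\psi=\ip h\psi\qquad(\psi\in H),
\end{equation}
and put $\Phi(p)=\ip hu=\E_p(u,u)+s\|u\|^2$. Denote by $|L|$ the norm of a
linear form $L$ on $H$ for the scalar product on the left of
\eqref{weak}. Along a smooth path of matrices, differentiation of an
inverse operator gives
\begin{equation}\label{var}
\Phi'=-\E_{p'}(u,u),\qquad
\Phi''=-\E_{p''}(u,u)+2\,|\E_{p'}(u,\cdot)|^2.
\end{equation}
As $h$ does not depend on the frame, $\Phi$ is invariant under conjugation
by $O(d)$.

Take $p_t=\mathrm{diag}(e^{2t},e^{-2t},\dots,e^{-2t})$ and write $\Phi(t)$
for $\Phi(p_t)$. Averaging a test function over the frames does not
increase the norm of its gradient, so $\Phi(0)\le\|h\|_*^2$. Set
$$\alpha=\|Z_1u\|^2,\qquad\beta=\sum_{i\ge2}\|Z_iu\|^2,$$
so that $\Phi=\alpha+\beta+s\|u\|^2$, and define
\begin{align*}
L_1(\psi)&=\ip{Z_1u}{Z_1\psi}-\sum_{i\ge2}\ip{Z_iu}{Z_i\psi},\\
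L_i(\psi)&=\ip{Z_1u}{Z_i\psi}+\ip{Z_iu}{Z_1\psi}\qquad(i\ge2).
\end{align*}

\emph{Stretching.} For the path $p_t$, \eqref{var} reads
\begin{equation}\label{stretch}
\Phi'=2(\beta-\alpha),\qquad\Phi''=-4(\alpha+\beta)+8|L_1|^2.
\end{equation}
In particular $|\Phi'|\le2\Phi$ and $\Phi(t)\le e^{2t}\Phi(0)$.

\emph{Rotating.} Conjugate $p_t$ by the rotations of the plane
$(e_1,e_i)$. With $\sigma=e^{2t}-e^{-2t}$, at angle zero we have
$$p'=\sigma(e_1e_i^T+e_ie_1^T),\qquad p''=2\sigma(e_ie_i^T-e_1e_1^T).$$
Since $\Phi$ is constant along this path, \eqref{var} gives
$\sigma|L_i|^2=\|\partial_iu\|^2-\|\partial_1u\|^2$. Hence, for $t\ge1$,
\begin{equation}\label{rot}
\sum_{i\ge2}|L_i|^2=\frac{e^{2t}\beta-(d-1)e^{-2t}\alpha}{\sigma}
=\beta+O(e^{-4t}\Phi).
\end{equation}

\emph{A sum of squares.} Let $D=\alpha+\beta-\sum_{j=1}^d|L_j|^2$. Let
$\psi_j\in H$ represent $L_j$, so that
$$|L_j|^2=2L_j(\psi_j)-\sum_i\|Z_i\psi_j\|^2-s\|\psi_j\|^2.$$
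By \eqref{comm},
$$\sum_{i,j}\|Z_i\psi_j\|^2=\Big\|\sum_jZ_j\psi_j\Big\|^2
+\sum_{i<j}\|Z_i\psi_j-Z_j\psi_i\|^2.$$
Put
\begin{equation}\label{rest}
r_1=Z_1u-\sum_jZ_j\psi_j,\qquad
r_i=Z_iu+Z_i\psi_1-Z_1\psi_i\quad(i\ge2).
\end{equation}
Expanding the squares, we find
\begin{equation}\label{squares}
D=\sum_j\|r_j\|^2+\sum_{2\le i<j}\|Z_i\psi_j-Z_j\psi_i\|^2
+s\sum_j\|\psi_j\|^2.
\end{equation}

\emph{Integrating.} By \eqref{stretch} and \eqref{rot},
$$(\Phi'+2\Phi)'=-8D+O(e^{-2t}\Phi(0))\qquad(t\ge1).$$
Both $D$ and $\Phi'+2\Phi$ are nonnegative. So $\int_1^\infty D\,dt$ and
$\Phi'+2\Phi$ are $O(\Phi(0))$, and therefore
\begin{equation}\label{budget}
\sup_t\Phi(t)+\int_1^\infty D\,dt\lesssim\|h\|_*^2,
\end{equation}
uniformly in $s$.

Finally, test \eqref{weak} against $S_k^*f$ with $f\in C_c^\infty(G)$. By
\eqref{parts},
$$S_kh=sS_ku+\sum_jS_{k_j}Z_ju.$$
With $s=1$, this and \eqref{budget} give \eqref{est1}. For general $s$,
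replace $Z_ju$ by its expression from \eqref{rest} and move the derivatives
of the $\psi_j$ onto $k$ by \eqref{parts}. Using \eqref{squares}, we get
$$\|S_kh\|\lesssim\sqrt{s\Phi}+\|k\|_{W^{2,1}}\sqrt{D/s},$$
and \eqref{est2} follows from \eqref{budget}.
\end{proof}

\begin{cor}\label{erg}
For $h\in L^2(M)$, the averages $\frac1T\int_0^Th\circ\varphi_\tau\,d\tau$
converge in $L^2(\F)$ to the orthogonal projection of $h$ on the parallel
sections.
\end{cor}

\begin{proof}
Parallel sections are invariant. Their orthogonal complement is the closure
of the space of divergences of smooth compactly supported vector fields
with values in the bundle. Let $h$ be such a divergence. It is bounded and
Lipschitz, and $\|h\|_*<\infty$. By von Neumann's theorem, its averages and
$\A_th$ have a common limit $\bar h$. For fixed $\eta$, \eqref{est2} gives
a sequence $t\to\infty$ along which $\|S_{k^\eta}h\|\to0$, hence
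$\|1_G\A_th\|\to0$. Lemma~\ref{bad} gives
$\|\bar h\|\lesssim\sqrt\eta\,\|h\|_\infty$ for all $\eta$, so $\bar h=0$.
\end{proof}

For a rational polygon and the trivial bundle, this corollary is a
consequence of the theorem of Kerckhoff, Masur and Smillie \cite{KMS}.

\section{The blocking theorem}\label{secblock}

Let $W$ be the group of linear parts of $\Gamma$, and $\Lambda$ its
subgroup of translations. Almost every ray can be unfolded for all time, so
$\Gamma\P$ is dense in $\R^d$.

If $\Gamma$ is discrete, the classical midpoint argument applies. By
Bieberbach's theorem, $\Lambda$ is a lattice of finite index in $\Gamma$.
The sets $S=\Gamma x\cup\Gamma y$ and $S'=\frac12(x+S)\setminus S$ are
finite unions of cosets of $\Lambda$. An unfolded trajectory $[x,gy]$ meets
$S'$ halfway between $x$ and its next point in $S$. So the finite set
$\P\cap\Gamma S'$ blocks $(x,y)$.

From now on in this section, \emph{$\Gamma$ is not discrete}.

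\subsection*{Rational polyhedra}

Suppose that $W$ is finite. Then $\Lambda$ is finitely generated, spans
$\R^d$ and is not discrete, so its rank is greater than $d$. Let $X$ be the
manifold obtained with $\Gamma'=W$. Choose a lift $\tilde w\in\Gamma$ of
each $w\in W$, with $\tilde1=1$, and put $\pi(x,w)=\tilde wx$. These charts
differ by translations in $\Lambda$. Each unit vector $v$ thus defines a
linear flow on $X$, still denoted by $\varphi_\tau$, and a cocycle
$c_\tau:X\to\Lambda$ such that
$$\pi(q)+\tau v=\pi(\varphi_\tau q)+c_\tau(q).$$
For a character $\chi$ in the torus $\widehat\Lambda$, consider the unitary
group $U^\chi_\tau f=\chi(c_\tau)\,f\circ\varphi_\tau$ on $L^2(X)$.

\begin{lem}\label{noeigen}
For almost every $v$ and almost every $\chi$, the group $U^\chi$ has no
eigenvector.
\end{lem}

\begin{proof}
A character $\chi\ne1$ defines a flat line bundle on $X$. It has no nonzero
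parallel section, because the manifold obtained with $\Gamma'=\Gamma$ is
connected. By Corollary~\ref{erg}, for each $\chi\ne1$ and almost every
$v$,
\begin{equation}\label{twist}
\frac1T\int_0^T\!\!\int_X\chi(c_\tau)\,dq\,d\tau\longrightarrow0.
\end{equation}
The same corollary with the trivial bundle shows that the flow is ergodic
for almost every $v$.

The cocycle jumps by a fixed element of $\Lambda$ when a given face of a
sheet is crossed in a given sense, and by its opposite in the other sense.
Computing the flux through the faces, we see that $c_\tau$ is integrable in
$\Lambda\otimes\R$, uniformly for $0\le\tau\le1$, and that the mean
$\mu(v)$ of $c_1$ is linear in $v$. As the rank of $\Lambda$ exceeds $d$,
some nonzero linear form $\ell$ on $\Lambda\otimes\R$ vanishes on all the
$\mu(v)$. Fix an ergodic direction $v$ for which \eqref{twist} holds for
all the nontrivial characters $e^{i\varepsilon\ell}$ with $\varepsilon$
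rational.

The rest of the argument follows an idea of Moore and Schmidt \cite{MS}.
Eigenvectors have constant modulus, so the characters which admit one form
a subgroup of $\widehat\Lambda$. It is an analytic set. Assume that it has
positive measure. Then it is open, hence equal to $\widehat\Lambda$. By the
Jankov--von Neumann selection theorem, we can choose eigenvectors $f_\chi$
of modulus one, measurably in $\chi$. Let $F(q,q')\in L^2(\widehat\Lambda)$
be the function $\chi\mapsto f_\chi(q)\overline{f_\chi(q')}$. The
eigenvalues cancel in the identity
$$\chi\big(c_\tau(q)-c_\tau(q')\big)
=F(q,q')(\chi)\,\overline{F(\varphi_\tau q,\varphi_\tau q')(\chi)}.$$
With probability at least $0.99$, $F$ lies in a fixed compact set of
functions of modulus one. The products $F_1\overline{F_2}$ of elements of
this set form a compact subset of $L^2(\widehat\Lambda)$. It contains only
finitely many of the orthonormal functions $\chi\mapsto\chi(c)$,
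$c\in\Lambda$. Hence there are a finite set $K\subset\Lambda$ and elements
$m_\tau\in\Lambda$ such that
$$|\{c_\tau\in m_\tau+K\}|\ge0.98\qquad\text{for all }\tau\ge0.$$
By the cocycle identity, $m_{\tau+\tau'}-m_\tau-m_{\tau'}\in K+K-K$. Also,
$m_\tau$ is bounded on $[0,1]$. So $m_\tau$ stays at bounded distance from
a linear function of $\tau$, which is $\tau\mu(v)$ by the ergodic theorem.
Thus $|\ell(c_\tau)|$ is bounded independently of $\tau$ with probability
at least $0.98$. This contradicts \eqref{twist} for
$\chi=e^{i\varepsilon\ell}$ with $\varepsilon$ small.
\end{proof}

\begin{lem}\label{three}
Let $0<\lambda<1$ and $c\in\R^d$. Let $P(\tau)$ be the probability, for
uniform $q$ and $v$, that $c_{\lambda\tau}(q)=\lambda c_\tau(q)+c$. Then
$\int_0^TP(\tau)\,d\tau=o(T)$.
\end{lem}

\begin{proof}
For $\tau<\tau'$, invariance of the measure shows that $P(\tau'-\tau)$ is
the probability that
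$$c_{(1-\lambda)\tau+\lambda\tau'}-(1-\lambda)c_\tau-\lambda c_{\tau'}-c=0.$$
We detect this equality by averaging over the characters $\chi$ of the
countable group generated by $\Lambda$, $\lambda\Lambda$ and $c$. Their
restrictions to $\Lambda$ are uniformly distributed. Put
$f(\tau)=\chi(c_\tau(q))$. For $f_1,f_2$ of modulus one, Plancherel's
formula gives
$$\Big|\frac1{T^2}\iint_{[0,T]^2}f\big((1-\lambda)\tau+\lambda\tau'\big)
f_1(\tau)f_2(\tau')\Big|
\le C_\lambda\sup_{a\in\R}\Big|\frac1T\int_0^Tf(\tau)e^{ia\tau}d\tau\Big|.$$
We bound the supremum as in the uniform Wiener--Wintner theorem \cite{B}.
By van der Corput's inequality and Birkhoff's theorem, the upper limit of
its square is almost surely at most
$\frac2R\int_0^R|\int_X\chi(c_r)\,dq|\,dr$, for every integer $R\ge1$. By
Lemma~\ref{noeigen} and Wiener's lemma, this tends to zero as $R\to\infty$
for almost every $(v,\chi)$. Dominated convergence gives
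$\int_0^T(T-\tau)P(\tau)\,d\tau=o(T^2)$, and the lemma follows.
\end{proof}

\subsection*{One blocking point}

We now allow $W$ to be infinite. A trajectory is given by its origin $x$,
its direction $v$ and its length $\tau$; its end is denoted by $y$. We
measure families of trajectories by $\tau^{d-1}dx\,dv\,d\tau$. This is also
the integral over $(x,y)$ of the counting measure. A family is
\emph{negligible} if its members of length at most $T$ have measure
$o(T^d)$.

By Corollary~\ref{erg}, among the trajectories of length at most $T$,
\begin{equation}\label{equi}
\text{the law of $(x,v,y)$ tends weakly to the uniform law.}
\end{equation}
So those for which $(x,v,y)$ lies in a given semialgebraic set of positive
codimension are negligible.

\begin{lem}\label{one}
Let $z$ be a rational map from $\R^d\times\R^d$ to $\R^d$. The trajectories
which pass through $z(x,y)$ at an interior time are negligible.
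\end{lem}

\begin{proof}
Unfolding such a trajectory from its passage through $z(x,y)$, we get
\begin{equation}\label{line}
z(x,y)=(1-\lambda)\,ax+\lambda\,by,\qquad a,b\in\Gamma,\quad0<\lambda<1.
\end{equation}
For given $a$ and $b$, the collinearity of $z$, $ax$ and $by$ holds either
identically or on a null set. So we may assume that \eqref{line} is an
identity, in which $\lambda$ is a rational function. Let $A,B$ be the
linear parts of $a,b$. At our trajectory $by-ax=\tau Av$, and
differentiation gives
\begin{equation}\label{diff}
z_x=(1-\lambda)A+\tau Av\,(\nabla_x\lambda)^T,\qquad
z_y=\lambda B+\tau Av\,(\nabla_y\lambda)^T.
\end{equation}
In particular,
\begin{equation}\label{perp}
z_x^Tu=(1-\lambda)A^{-1}u,\qquad z_y^Tu=\lambda B^{-1}u
\qquad\text{for all }u\perp Av.
\end{equation}
We claim that $\nabla_x\lambda=0$ outside a negligible family. Call a
matrix conformal if it is a scalar multiple of an orthogonal matrix.

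\emph{First case: $z_x$ is not everywhere conformal.} Then it is conformal
only on a proper algebraic subset. Fix $(x,y)$ outside this subset, and
consider the directions $v$ for which \eqref{perp} has a solution
$(\lambda,A,B)\in(0,1)\times O(d)^2$. For these, $z_x^T$ maps $(Av)^\perp$
onto $v^\perp$. If $z_x$ is singular, this determines $\pm v$. If $z_x$ is
invertible, an open set of such directions would give an open set of
vectors $u$ with
$$|z_x^Tu|+|z_y^Tu|=|u|.$$
Then $|u|^2|z_x^Tu|^2$ would be the square of a polynomial. Since $|u|^2$
is irreducible over $\R$, it would divide $|z_x^Tu|^2$, and $z_x$ would be
conformal. So the possible triples $(x,v,y)$ lie in a semialgebraic set of
positive codimension, and the whole family is negligible.

\emph{Second case: $z_x$ is everywhere conformal}, with ratio
$\kappa(x,y)\ge0$. By \eqref{perp}, $\lambda=1-\kappa$ near $(x,y)$. By
\eqref{diff}, the matrix $I+\frac\tau{1-\lambda}v(\nabla_x\lambda)^T$ is
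orthogonal. Its transpose fixes $v^\perp$ pointwise, so it preserves
$\R v$, and $\nabla_x\lambda\in\R v$. Hence either $\nabla_x\lambda=0$ or
$v=\pm\nabla_x\kappa/|\nabla_x\kappa|$. The latter condition has positive
codimension, which proves the claim.

Reversing time, we get the same conclusion for $\nabla_y\lambda$. After
discarding another null set, we may assume that the function $\lambda$ is
constant. Then $z$ is affine, and it determines $\lambda$, $A$ and $B$.
Unfolded from $x$, the trajectory is the segment $[x,a^{-1}by]$.

Suppose that $W$ is infinite. A finitely generated linear group is
residually finite (Malcev), so $W$ has arbitrarily large finite quotients
$\Gamma'$ through which the determinant factors. In the corresponding
manifold, our trajectories go from the sheet $1$ to the fixed sheet
$A^{-1}B$. By Corollary~\ref{erg}, their upper density is at most
$1/\#\Gamma'$. So they are negligible.

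Suppose that $W$ is finite, and let $q=(x,1)$, $w_1=A^{-1}$,
$w_2=A^{-1}B$. For almost every pair, $z(x,y)$ is not on a face. Then
$a^{-1}=\tilde w_1+c_{\lambda\tau}(q)$ and
$a^{-1}b=\tilde w_2+c_\tau(q)$. Apply $a^{-1}$ to the identity \eqref{line}
and evaluate it at $(0,0)$:
$$c_{\lambda\tau}(q)=\lambda c_\tau(q)+\lambda\tilde w_2(0)
-\tilde w_1(z(0,0)).$$
The constant on the right depends only on $z$, so Lemma~\ref{three}
applies.
\end{proof}

\subsection*{Finitely many blocking points}

Call a pair $(x,y)$ of interior points \emph{generic} if no line through
two distinct points of $\Gamma x$ meets $\Gamma y$, and symmetrically. The
other pairs form a meagre null set.

Let a generic pair be blocked by a finite set. Suppose that a point of this
set lies on two distinct trajectories. Unfolded from this point, they give
distinct segments $[ax,by]$ and $[a'x,b'y]$. By genericity, these segments
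are not collinear. The blocking point is then the point of the first line
nearest to the second line, which is a rational function of $(x,y)$
determined by $a,b,a',b'$. A blocking point which lies on only one
trajectory $[x,gy]$ can be replaced by $(1-\lambda)x+\lambda gy$, with
$\lambda>0$ small and rational. Thus the pair is blocked by points
$z_1(x,y),\dots,z_m(x,y)$, where the $z_i$ belong to a fixed countable set
of rational maps, none of which is identically $x$ or $y$.

For such a list, let $Y$ be the set of interior pairs at which the $z_i$
are defined and every trajectory from $x$ to $y$ contains some $z_i(x,y)$.
Trajectories persist when their ends are moved slightly, so $Y$ is closed
in the open set of interior pairs where the $z_i$ are defined. By
Lemma~\ref{one},
\begin{equation}\label{Y}
\iint_YN(x,y,T)\,dx\,dy=o(T^d).
\end{equation}
By \eqref{equi}, $Y$ has empty interior, so it is nowhere dense. There are
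only countably many lists.

Therefore \textbf{the finitely blocked pairs form a meagre set}, and
Theorem~\ref{block} is proved.

\section{The counting theorem}

Let $d\le3$. Let $M$ be the double of $\P$, rescaled to have volume one,
with the trivial bundle. Let $\nu_T(x,y)$ be the number of geodesics of $M$
from $x$ to $y$ of length at most $T$, divided by $\vol B_T$. We will show
that, for integers $n\ge2$,
\begin{equation}\label{goal}
\iint_{M\times M}\ \sup_{e^{4n}\le T\le e^{8n}}|\nu_T-1|
\lesssim n^{-1/6}(\log n)^2.
\end{equation}
Since the number of geodesics increases with $T$, it suffices to take the
supremum over $\T=\{e^{j/n}:4n^2\le j\le8n^2\}$. As $\#\T\lesssim n^2$, we
may ignore any error which, for each $T$, has norm $O(n^{-3})$ in
$L^1(M\times M)$.

The exponential map is a local isometry. So $\nu_T\,dx\,dy$ is the law of
the ends of a geodesic with uniform initial frame, run for the time $Tr$,
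where $r$ has the even density
$$p(r)=\tfrac d2|r|^{d-1}1_{[-1,1]}(r).$$
Changing the law of the length changes the law of the ends by no more, in
total variation.

Cut the simplices of a triangulation of $M$ by the dyadic cubes of side
$2^{-j}$. This gives nested partitions into $O(2^{dj})$ convex cells. Let
$\Pi_j$ be the conditional expectations, $\Delta_0=\Pi_0$ and
$\Delta_j=\Pi_j-\Pi_{j-1}$. The Poincar\'e inequality on convex sets gives
$$\|\Delta_jf\|_*\lesssim2^{-j}\|f\|\quad(j\ge1).$$
Any two simplices are joined by a chain of simplices sharing facets, so the
Poincar\'e inequality also holds on $M$, and
$\|\Delta_0f-\int f\|_*\lesssim\|f\|$.

Suppose that an operator $K$ on $L^2(M)$ satisfies
$\|\Delta_iK\Delta_j\|\le C_0\,2^{-i-j}$ for all $i,j$. This block has rank
$O(2^{d\min(i,j)})$. Summing the squares of the Hilbert--Schmidt norms and
using $d\le3$, we get
\begin{equation}\label{hs}
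\|K\|_\HS\lesssim C_0,\qquad\|K-\Pi_JK\Pi_J\|_\HS\lesssim C_0\,2^{-J/2}.
\end{equation}
We identify operators with their kernels, so that
$\|K\|_{L^1}\le\|K\|_{L^2}=\|K\|_\HS$.

\subsection*{Small scales}

Let $\varepsilon=n^{-3}$ and $J=\lceil18\log_2n\rceil$. For $T\in\T$, use
the operators of Section~\ref{setup} with $t=\log T$ and
$\eta=\varepsilon$, and the densities
$$k(\xi)=\prod_{j\ge1}\varrho_\varepsilon(\xi_j),\qquad
\tilde k(\xi)=(p*\varrho_\varepsilon)(\xi_1)
\prod_{i\ge2}\varrho_\varepsilon(\xi_i).$$
Let $K$ be the operator on $L^2(M)$ given by the form
$\ip{S_kf}{S_{\tilde k}\tilde f}$. By \eqref{est1}, and the trivial bound
$\|S_k\|,\|S_{\tilde k}\|\le1$ for the index $0$, we may apply \eqref{hs}
with $C_0\lesssim\varepsilon^{-2}$. Thus
$\|K-\Pi_JK\Pi_J\|_\HS\lesssim n^{-3}$.

Take independent $\omega,\xi,\tilde\xi$, the first uniform and the others
with densities $k$ and $\tilde k$. The kernel of $K$ is the law of the base
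points of $(\omega+\xi,\omega+\tilde\xi)$, restricted to the event
$\omega\in G$. Since $\Omega$ is convex and translations preserve the
measure, it is dominated by the law of the base points of
$(\omega,\omega+(\tilde\xi-\xi))$. By Lemma~\ref{bad}, their masses differ
by $O(\varepsilon)$. The second law is that of the ends of a geodesic with
uniform initial direction and length $T\sqrt{r^2+\theta^2}$. Here $r$ has
density $p*\varrho_\varepsilon*\varrho_\varepsilon$, and
$\theta=O(T^{-2})$ is independent of $r$. The density of
$\sqrt{r^2+\theta^2}$ is within $O(\varepsilon+T^{-2})$ of
$2p\,1_{[0,1]}$ in $L^1$. Hence $\|\nu_T-K\|_{L^1}\lesssim n^{-3}$, and
$$\|\nu_T-\Pi_J\nu_T\Pi_J\|_{L^1}\lesssim n^{-3}.$$

\subsection*{Large scales}

It remains to study $\Pi_J\nu_T\Pi_J$. Let $Q,Q'$ range over the cells of
level $J$ of positive volume. Their number $L$ is at most a constant times
a power of $n$. Put $\mu_Q=1_Q/|Q|$ and
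$$\mathcal B_Tf=\int(p*\varrho_\varepsilon)(r)\,f\circ\varphi_{Tr}\,dr.$$
Up to an error $O(\varepsilon)$ in $L^1$, the value of $\Pi_J\nu_T\Pi_J$ on
$Q\times Q'$ is $\ip{\mathcal B_T\mu_Q}{\mu_{Q'}}$.

We now use a much shorter time $e^t$, with $t\in[n,2n]$, and take
$\eta=n^{-1/6}$ and $G=G(t,\eta)$. The time weights of $\mathcal B_T$ and
$\A_t\mathcal B_T\A_t$ differ by $O(e^t/T)$ in $L^1$. So we may replace
$\ip{\mathcal B_T\mu_Q}{\mu_{Q'}}-1$ by
$\ip{\mathcal B_T(\A_t\mu_Q-1)}{\A_t\mu_{Q'}-1}$. Define
$$e_Q=S_{k^\eta}\mu_Q-1\ \text{ on }G,\qquad
e_Q=\A_t\mu_Q-1\ \text{ outside }G.$$
Pointwise, $|Q||e_Q|\le1$ and $\sum_Q|Q||e_Q|\le2$, and the same holds for
$\A_t\mu_Q-1$. A displacement of length $O(e^{-t})$ crosses the boundary of
a cell with probability $O(Le^{-t})$, so
$$\sum_Q|Q|\,\|e_Q-(\A_t\mu_Q-1)\|_{L^1}\lesssim Le^{-n}.$$
All these errors are uniform in $t$. We are therefore reduced to bounding
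\begin{equation}\label{reduced}
\sum_{Q,Q'}|Q||Q'|\max_{T\in\T}
\Big|\frac1n\int_n^{2n}\ip{\mathcal B_Te_Q}{e_{Q'}}\,dt\Big|.
\end{equation}

\emph{The part outside $G$.} Let $E=\F\setminus G$ and
$\M f=\sup_R\frac1{2R}\int_{-R}^R|f\circ\varphi_\tau|\,d\tau$. The operator
$\mathcal B_T$ is self-adjoint and $|\mathcal B_Tf|\lesssim\M f$, so for
all $T$
\begin{equation}\label{outside}
\big|\ip{\mathcal B_Te_Q}{e_{Q'}}-\ip{\mathcal B_T1_Ge_Q}{1_Ge_{Q'}}\big|
\lesssim\int_E\big(|e_Q|\,\M e_{Q'}+|e_{Q'}|\,\M e_Q\big).
\end{equation}
We use the weighted maximal inequality
$$|E\cap\{\M f>a\}|\lesssim\frac1a\int|f|\,\M1_E.$$
On the real line it is due to Fefferman and Stein \cite{FS}, and it passes
to flows by integration over long orbit segments. The unweighted inequality
gives $\int\M1_E\lesssim\eta\log n$. Take $f=|Q|e_Q$, integrate over
$a\in[1/L,1]$, use the trivial bound for $a<1/L$, and sum over $Q$:
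$$\sum_Q|Q|\int_E\M e_Q\lesssim|E|+\log L\int\M1_E\lesssim\eta(\log n)^2.$$
So \eqref{outside} contributes $O(n^{-1/6}(\log n)^2)$ to \eqref{reduced}.

\emph{The part inside $G$.} Let $V_tf=S_{k^\eta}(\Pi_Jf-\int f)$, and let
$\mathcal X$ be the self-adjoint generator of the flow on $L^2(\F)$. For a
bounded real Borel function $b$, put
$$R[b]=\frac1n\int_n^{2n}V_t^*\,b(\mathcal X)\,V_t\,dt.$$
By \eqref{est2} with $s=n^{-1/6}$ and
$\|k^\eta\|_{W^{2,1}}\lesssim n^{1/3}$, we have
$\|\Delta_iR[1]\Delta_j\|\lesssim n^{-1/6}2^{-i-j}$. So \eqref{hs} gives
$\|R[1]\|_\HS\lesssim n^{-1/6}$.

The map $R$ preserves positivity, and the product of two positive
Hilbert--Schmidt operators has nonnegative trace. Splitting functions into
positive and negative parts, we obtain for any finite family $(b_i)$
\begin{equation}\label{orth}
\sum_i\|R[b_i]\|_\HS^2\le\Big\|R\Big[\sum_i|b_i|\Big]\Big\|_\HS^2
\lesssim n^{-1/3}\,\Big\|\sum_i|b_i|\Big\|_\infty^2.
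\end{equation}

Now $\mathcal B_T=b_T(\mathcal X)$, where $b_T(\sigma)=b(T\sigma)$ and $b$
is the Fourier transform of $p*\varrho_\varepsilon$. The function $b$ is
real. Its total variation is $O(\log n)$, because
$|\widehat p(\sigma)|+|\widehat p\,'(\sigma)|\lesssim(1+|\sigma|)^{-1}$.
The remaining part of \eqref{reduced} is the $L^1$ norm of the function
$\max_{T\in\T}|R[b_T](x,y)|$.

We bound it by the Rademacher--Menshov argument. Let $T_0$ be the least
element of $\T$. Each $b_T-b_{T_0}$ is a sum of increments over dyadic
blocks of $\T$, at most one of each of the $O(\log n)$ sizes. The absolute
values of the increments of a given size add up to $O(\log n)$. Applying
\eqref{orth} to each size, and to $b_{T_0}$, we get
$$\Big\|\max_{T\in\T}|R[b_T]|\Big\|_{L^2(M\times M)}
\lesssim n^{-1/6}(\log n)^2.$$
This proves \eqref{goal}.

Multiply \eqref{goal} by $n^{1/7}$ and sum over $n=2,4,8,\dots$ The series
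converges, so $\sup_{T\ge e^8}(\log T)^{1/7}|\nu_T-1|$ is integrable, hence
finite almost everywhere. Finally, the trajectories from $x$ to $y$ in $\P$
are the geodesics from one lift of $x$ to either lift of $y$, and
$\vol M=2\vol\P$.

Therefore \textbf{almost every pair satisfies the asymptotic formula} of
Theorem~\ref{count}.

\section{Conclusion}

The two theorems combine into a statement about almost every pair.

\begin{cor}
Let $\P$ be a polygon in $\R^2$ or a polyhedron in $\R^3$. Almost every
point of $\P$ illuminates almost every other point. Moreover, either all
pairs are finitely blocked or almost none are, according to whether
$\Gamma$ is discrete or not.
\end{cor}

\begin{proof}
The first assertion is contained in Theorem~\ref{count}. If $\Gamma$ is not
discrete, Theorem~\ref{count}, \eqref{Y} and Fatou's lemma show that each
of the countably many sets $Y$ of Section~\ref{secblock} is null.
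\end{proof}

The table $\P_\alpha$ of \cite{M1} has parallel sides at incommensurable
distances. Its group $\Gamma$ is thus not discrete, which places that
example within Theorem~\ref{block}.

The hypothesis $d\le3$ was needed only for \eqref{hs}, and we do not know
whether Theorem~\ref{count} holds in higher dimension. The method does not
count the trajectories between two prescribed points, such as vertices,
and it does not decide whether every table can be entirely illuminated from
one point.

\end{document}
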